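\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{rmk}{Remark}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cP}{\mathcal P}
\newcommand{\Hl}{\mathsf H}
\newcommand{\E}{\mathbb E}

\begin{document}
\title{Almost Lipschitz Logarithmic and Exponential Maps\\ for Multivariate Distributional Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Methods that use the modes of variation of distributional data rely on two maps. A logarithmic map carries distributions to a Hilbert space, and an exponential map carries fitted means and principal components back. On the real line both maps are Lipschitz for the Wasserstein metric. In higher dimension the usual logarithmic map is only $1/3$-H\"older. We prove that this loss of a power can be avoided in every dimension. There is a $1$-Lipschitz map from the quadratic Wasserstein space over $[0,1]^d$ to a Hilbert space, with a left inverse that is defined on the \emph{whole} Hilbert space and is H\"older continuous with every exponent below one. Thus the Wasserstein space is an almost Lipschitz retract of Hilbert space. No regularity of the distributions is assumed, and exponent one is impossible for $d\ge3$. The proof combines a Kirszbraun theorem for Wasserstein-valued maps, whose loss at resolution $\delta$ is $O(\sqrt{\log(1/\delta)})$, with an embedding of subpolynomial distortion. We deduce stable dimension reduction and risk bounds for multivariate $k$-centers clustering.
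\end{abstract}

\section{Introduction}
Partitioning methods of cluster analysis group observations around centers. In $k$-means a center is a point. In the $k$-centers approach of Chiou and Li \cite{CL} it is a mean together with a few principal components, so that groups which differ only in how they vary can be separated. This approach needs a linear structure on the data.

Distributional data, in which each observation is a probability measure, have no linear structure that is evidently compatible with the Wasserstein metric. On the real line there is one: the logarithmic map is an isometry onto a convex subset of a Hilbert space. Geodesic principal component analysis \cite{BGKL} rests on this fact, and so does the Wasserstein $k$-centers clustering of Okano and Imaizumi \cite{OI}. These authors identify the failure of the isometry as an obstacle to treating multivariate distributions.

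Several multivariate substitutes have been studied. Linearized optimal transport \cite{WS} represents a measure by its optimal transport map from a reference measure. This representation is H\"older continuous on compactly supported measures \cite{MDC,DM}, and its optimal exponent was recently shown to be $1/3$ for $d\ge2$ \cite{OA,WW}. Sliced and kernel mean embeddings are bi-H\"older with exponents that deteriorate with $d$; see Letrouit and M\'erigot \cite{LM}, who also treat moment classes. The hierarchical partitions used for the $1$-Wasserstein distance \cite{Ch,IT} give exponent $1/2$ for the quadratic distance, up to logarithms. On the negative side, Andoni, Naor and Neiman \cite{ANN} rule out bi-Lipschitz embeddings for $d\ge3$. These results leave open whether a power of the distance must be lost.

An embedding, however accurate, solves only half of the problem. A mean of embedded data, or a projection onto principal components, lies outside the image and represents no distribution. We need a stable way to return from an \emph{arbitrary} point of the Hilbert space. Neither obvious candidate works: nearest points need not be unique, and the mixture $(1-t)\mu+t\nu$ is in general only $1/2$-H\"older in $t$.

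In this paper, we prove that both halves can be solved at once. For every $d$ there are maps $\Log$ and $\Exp$ between the Wasserstein space over $[0,1]^d$ and a Hilbert space such that $\Exp\circ\Log$ is the identity, $\Log$ is $1$-Lipschitz, and $\Exp$ has modulus of continuity $t^{1-o(1)}$ on the whole space (Theorem \ref{thm:main}).

The result has three merits. First, it covers all distributions on the cube, including atomic and disconnected ones, and its exponent is optimal. Second, it transfers estimators: any procedure in Hilbert space yields a distribution-valued procedure whose rate exponent is preserved up to an arbitrarily small loss. Third, it has consequences that do not mention the maps at all, namely an extension theorem and a stable form of dimension reduction for Wasserstein space.

Section \ref{sec:pre} fixes notation. Section \ref{sec:method} explains the two constructions and the resulting clustering procedure. Section \ref{sec:theory} states the results, and Section \ref{sec:disc} discusses their limits. All proofs are in the supplementary material.

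\section{Preliminary}\label{sec:pre}
\subsection{Wasserstein Distance/Space}
Let $\Omega=[0,1]^d$, and let $\cP$ be the set of Borel probability measures on $\Omega$. For $\mu,\nu\in\cP$, put
\[
d_W(\mu,\nu)^2=\min\{\E|z_1-z_0|^2:\ z_0\sim\mu,\ z_1\sim\nu\}.
\]
The space $(\cP,d_W)$ is compact, with diameter $\sqrt d$, and $d_W^2$ is jointly convex under mixtures. We write $\mu(f)=\int f\,d\mu$. Constants $C$ depend only on $d$, constants $C_\epsilon$ depend only on $d$ and $\epsilon\in(0,1)$, and both may change from line to line.

\subsection{Geodesic}
For an optimal coupling $(z_0,z_1)$, put $z_s=(1-s)z_0+sz_1$ and let $\mu_s$ be its law. Then $d_W(\mu_s,\mu_{s'})=|s-s'|\,d_W(\mu,\nu)$ for $s,s'\in[0,1]$.

\section{Method}\label{sec:method}
\subsection{Setting}
We observe $\nu_1,\dots,\nu_n\in\cP$ and seek $K$ clusters, each with at most $M$ modes of variation. From now on, $\Log:\cP\to\mathcal H$ and $\Exp:\mathcal H\to\cP$ denote the maps of Theorem \ref{thm:main}, not those of a tangent space. After a translation, $\|\Log\mu\|\le\sqrt d$ for all $\mu$.

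\subsection{Overview and Basic Principle}
The exponential map is built by extension. A mixture reacts badly to a change of weights because there may be no mass between the two supports to carry the flow. We therefore draw two distributions independently and average along the geodesic joining them. This puts mass where the flow has to pass. With harmonic weights, a convexity inequality bounds the energy of the resulting map.

The logarithmic map is built from the masses of the well-connected parts of a distribution. These parts depend on the distribution, and we select them at all scales by one strongly convex program. Integrating a test function that itself depends on $\mu$ does not give a Lipschitz coordinate. We replace the test function by a random one with the same mean, whose law changes slowly with $\mu$, and record the square root of this law together with a phase.

\begin{rmk}[Origin of the ideas]
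The reduction of extension to an averaged inequality is due to Ball \cite{Ba}; see also \cite{MN}. For Wasserstein-valued harmonic maps see \cite{La}. Inequality \eqref{eq:flux} is a form of Peyr\'e's inequality \cite{Pe}, and our use of a convex function to control it follows the Bellman function method. The convex program is modeled on length-constrained expander decompositions \cite{HRG}. The phases are suggested by the embedding of the snowflaked Heisenberg group in Hilbert space \cite{LN}.
\end{rmk}

\subsection{Specific Procedure}\label{sec:proc}
\paragraph{Transformation.} Put $g_i=\Log\nu_i$, and define the sample mean $\hat\nu_\oplus=\Exp(n^{-1}\sum_i g_i)$.

\paragraph{Fitting of Centers.} Let $\mathcal U$ be the set of $K$-tuples $(U_1,\dots,U_K)$ of affine subspaces of dimension at most $M$ that meet the ball $\{\|g\|\le\sqrt d\}$. Let $\hat U\in\mathcal U$ be a measurable minimizer of $n^{-1}\sum_i\min_c\dist(g_i,U_c)^2$.

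\paragraph{Classification and Prediction.} Assign a distribution $\nu$ to the cluster $c$ for which $\hat U_c$ is nearest to $\Log\nu$. Its predictive model $\tilde\nu$ is the image under $\Exp$ of the projection of $\Log\nu$ onto $\hat U_c$. The set $\Exp(\hat U_c)$ displays the modes of variation of the cluster.

\section{Theory}\label{sec:theory}
\subsection{The Retraction Theorem}
For $t>0$ put
\[
\ell(t)=\log(16+1/t),\qquad \Theta(t)=\exp\{\ell(t)^{2/3}(\log\ell(t))^{1/3}\}.
\]
As $t\to0$, the function $\Theta(t)$ grows more slowly than every power of $1/t$.

\begin{thm}\label{thm:main}
For every $d\ge1$ there are a separable Hilbert space $\mathcal H$ and maps $\Log:\cP\to\mathcal H$ and $\Exp:\mathcal H\to\cP$ such that $\Exp\circ\Log$ is the identity,
\[
\|\Log\mu-\Log\nu\|\le d_W(\mu,\nu),\qquad
d_W(\Exp g,\Exp g')\le\|g-g'\|\,\Theta(\|g-g'\|)^{C}
\]
for all $\mu,\nu\in\cP$ and all distinct $g,g'\in\mathcal H$. In particular, $d_W(\Exp g,\Exp g')\le C_\epsilon\|g-g'\|^{1-\epsilon}$ for every $\epsilon\in(0,1)$.
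\end{thm}

\begin{rmk}[Optimality of the exponent]
For $d\ge3$ the two maps cannot both be Lipschitz. By \cite[Theorem 1]{ANN}, the square root of every finite metric embeds in the Wasserstein space over $\mathbb R^3$ with distortion arbitrarily close to $1$. Truncation and scaling place the image in $\cP$. The square roots of expander metrics have unbounded Euclidean distortion, so $\cP$ has no bi-Lipschitz embedding in Hilbert space.
\end{rmk}

Theorem \ref{thm:main} is deduced from two statements at a fixed resolution. The first is the Kirszbraun theorem. Its constant depends neither on the dimension of the domain nor on the number of prescribed values.

\begin{prp}\label{prp:ext}
Let $A$ be a nonempty subset of a Hilbert space $\mathcal H$, let $\delta\in(0,1/2]$ and $\kappa\ge1$, and let $g:A\to\cP$ satisfy $d_W(g(a),g(a'))\le\kappa(\|a-a'\|+\delta)$. Then $g$ has an extension $G:\mathcal H\to\cP$ with
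\[
d_W(G(y),G(y'))\le C\kappa\sqrt{\ell(\delta)}\,(\|y-y'\|+\delta)\qquad(y,y'\in\mathcal H).
\]
\end{prp}

\begin{prp}\label{prp:emb}
For $\delta=2^{-N}$ with $N\ge N_0(d)$, there is a map $\Phi_N:\cP\to\ell_2$ such that
\[
\Theta(\delta)^{-C}\|\Phi_N\mu-\Phi_N\nu\|\le d_W(\mu,\nu)\le\Theta(\delta)^{C}\bigl(\|\Phi_N\mu-\Phi_N\nu\|+\delta\bigr)\qquad(\mu,\nu\in\cP).
\]
\end{prp}

\subsection{Consequences}
Call a map \emph{almost Lipschitz} if it is H\"older continuous with every exponent below one.

\begin{cor}\label{cor:geo}
(i) Every Lipschitz map from a subset of a Hilbert space to $\cP$ has an almost Lipschitz extension to the whole space.

(ii) Suppose that $\mathcal K\subset\cP$ is covered by $n\ge2$ balls of radius $\delta$. There are $k\le C\log n$, a $1$-Lipschitz encoder $\cP\to\mathbb R^k$ and an almost Lipschitz decoder $\mathbb R^k\to\cP$ whose composition moves each point of $\mathcal K$ by at most $C_\epsilon\delta^{1-\epsilon}$. The H\"older constants do not depend on $\mathcal K$, $n$ or $\delta$.
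\end{cor}

Part (ii) is the Wasserstein counterpart of the bound on stable manifold widths in Hilbert space in \cite{CDPW}, whose argument we follow.

\begin{cor}\label{cor:stat}
Let $\nu,\nu_1,\dots,\nu_n$ be independent random elements of $\cP$ with a common, arbitrary law. Put $\nu_\oplus=\Exp(\E\Log\nu)$ and $R_{K,M}=\inf_{U\in\mathcal U}\E\min_c\dist(\Log\nu,U_c)^2$. The procedure of Section \ref{sec:proc} satisfies
\[
\E\,d_W^2(\hat\nu_\oplus,\nu_\oplus)\le C_\epsilon n^{-1+\epsilon},\qquad
\E\,d_W^2(\nu,\tilde\nu)\le C_\epsilon\Bigl(R_{K,M}+K\sqrt{(M+1)/n}\Bigr)^{1-\epsilon}.
\]
Moreover, $R_{K,M}$ is at most the optimal Wasserstein $k$-means risk $\inf_{\mu_1,\dots,\mu_K}\E\min_c d_W^2(\nu,\mu_c)$.
\end{cor}

\section{Discussion}\label{sec:disc}
We have shown that multivariate distributional data can be moved to a Hilbert space and back with a subpolynomial loss. At the level of H\"older exponents, the Wasserstein space over a cube therefore behaves as it does over an interval.

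Some features of the univariate theory are not recovered. We do not claim that $\Log(\cP)$ is convex, or that geodesics become segments, and $\nu_\oplus$ need not be the Fr\'echet mean. Corollary \ref{cor:stat} concerns the risk of a global minimizer, not an iterative algorithm. The map $\Exp$ is obtained by a compactness argument, and we give no efficient way to compute it.

Three questions remain. What is the true order of the loss $\Theta$? Is there a computable pair of maps with the same exponents? Is $\cP$ almost Lipschitz equivalent to a convex subset of Hilbert space?

\appendix
\begin{center}{\Large Supplementary Material}\end{center}
Section \ref{sec:A} proves Proposition \ref{prp:ext}, Section \ref{sec:B} proves Proposition \ref{prp:emb}, and Section \ref{sec:C} proves Theorem \ref{thm:main} and the corollaries. Apart from Lemma \ref{lem:pot}, the first two sections are independent, and each has its own notation.

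\section{Extension of Wasserstein-Valued Maps}\label{sec:A}
\subsection{A Smooth Potential}
\begin{lem}\label{lem:pot}
Let $\mu,\nu\in\cP$ and $W=d_W(\mu,\nu)$. There is a function $\varphi$ on $\mathbb R^d$ with $2$-Lipschitz gradient such that $|\nabla\varphi|\le3\sqrt d$ on $\Omega$ and
\[
(\nu-\mu)(\varphi)\ge W^2/2,\qquad \mu(|\nabla\varphi|^2)\le4W^2,\qquad\nu(|\nabla\varphi|^2)\le4W^2.
\]
\end{lem}
\begin{proof}
For an optimal coupling, $z_1\in\partial f(z_0)$ almost surely, for some closed convex function $f$. The Moreau envelope $e(x)=\min_z\{f(z)+|z-x|^2/2\}$ satisfies $\nabla e(z_0+z_1)=z_1$, and $2\nabla e-\mathrm{id}$ is $1$-Lipschitz. Put $\varphi(z)=e(2z)-|z|^2$. Its gradient is $2$-Lipschitz, and $\nabla\varphi(z_{1/2})=z_1-z_0$. Hence
\[
|\nabla\varphi(z_s)-(z_1-z_0)|\le|2s-1|\,|z_1-z_0|.
\]
This gives $\varphi(z_1)-\varphi(z_0)\ge|z_1-z_0|^2/2$ and the gradient bounds.
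\end{proof}

Suppose that $\mu,\nu$ have positive densities $w,w'$, and that $(\nu-\mu)(f)=\int\nabla f\cdot J$ for all $f\in C^1$. Taking $f=\varphi$ and applying the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:flux}
d_W^2(\mu,\nu)\le32\int_\Omega\frac{|J|^2}{w+w'}.
\end{equation}

\subsection{Proof of Proposition \ref{prp:ext}}
\paragraph{Reduction to an Averaged Inequality.}
Since $\cP^{\mathcal H}$ is compact, it suffices to extend $g$ from $A\cap Y$ to $Y$, for each finite $Y$ meeting $A$. We thus assume $A\subset Y$. We show that for all symmetric weights $c_{yy'}>0$ on pairs of distinct points there is an extension $G:Y\to\cP$ with
\begin{equation}\label{eq:avg}
\sum_{y,y'}c_{yy'}d_W^2(G(y),G(y'))\le C\kappa^2\ell(\delta)\sum_{y,y'}c_{yy'}(\|y-y'\|^2+\delta^2).
\end{equation}
This suffices. The arrays that dominate $(d_W^2(G(y),G(y')))_{y,y'}$ for some extension $G$ form a closed set, which is convex because $d_W^2$ is convex. If the array $C\kappa^2\ell(\delta)(\|y-y'\|^2+\delta^2)$ were outside this set, a separating functional, perturbed to be positive, would contradict \eqref{eq:avg}.

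\paragraph{Averaged Geodesics.}
Let $U$ be uniform on $\Omega$. For $z\sim\mu$ independent of $U$, let $\mathcal T\mu$ be the mixture of the laws of $(1-\delta)z+\delta U$ and $U$, with weights $1-\delta^2$ and $\delta^2$. Then $d_W(\mathcal T\mu,\mu)\le C\delta$, and $\mathcal T\mu$ has a density with values in $[\delta^2,2\delta^{-d}]$.

Choose a geodesic $\mu_s$ from $g(a)$ to $g(a')$, using the reversed geodesic for $(a',a)$. Let $w_{aa'}=w_{a'a}$ be the density of $\mathcal T\int_0^1\mu_s\,ds$. Define a vector field $J_{aa'}$ by
\[
\int v\cdot J_{aa'}=(1-\delta^2)(1-\delta)\int_0^1(1-s)\,\E\bigl[v((1-\delta)z_s+\delta U)\cdot(z_1-z_0)\bigr]ds
\]
for bounded $v$. Then $w_{aa}=\mathcal Tg(a)$ and $J_{aa}=0$. The fundamental theorem of calculus and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:J}
\int f\,(w_{aa'}-w_{aa})=\int\nabla f\cdot J_{aa'},\qquad\int\frac{|J_{aa'}|^2}{w_{aa'}}\le d_W^2(g(a),g(a')).
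\end{equation}

Put $\Delta f(y)=\sum_{y'}c_{yy'}(f(y')-f(y))$. Let $H_y$ be the hitting distribution on $A$ of the random walk with conductances $c$ started at $y$. Thus $y\mapsto H_y(a)$ is harmonic off $A$. Define
\[
w^a_y=\sum_{a'}H_y(a')w_{aa'},\qquad J^a_y=\sum_{a'}H_y(a')J_{aa'},\qquad G_0(y)=\sum_aH_y(a)w^a_y .
\]
By the symmetry of $w_{aa'}$, we have $\sum_aH_y(a)w^a_{y'}=\sum_aH_{y'}(a)w^a_y$. Compare both $G_0(y)$ and $G_0(y')$ with this density. Convexity, \eqref{eq:flux} and \eqref{eq:J} give
\begin{equation}\label{eq:energy}
\sum_{y,y'}c_{yy'}d_W^2(G_0(y),G_0(y'))\le C\sum_{a}\sum_{y,y'}H_y(a)c_{yy'}\int\frac{|J^a_{y'}-J^a_y|^2}{w^a_y+w^a_{y'}}.
\end{equation}

\paragraph{A Green Identity.}
For distinct $a,a'\in A$, put $\bar c_{aa'}=\sum_yc_{a'y}H_y(a)$, and put $\bar c_{aa}=0$. Since $\Delta$ is symmetric, every function $f$ on $Y$ satisfies
\[
\sum_yH_y(a)\Delta f(y)=\sum_{a'}\bar c_{aa'}(f(a')-f(a)).
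\]
Let $X$ be a vector-valued function that is harmonic off $A$. Let $\Psi$ be a smooth function that vanishes at $X(a)$ together with its gradient, and write
\[
D_\Psi(x',x)=\Psi(x')-\Psi(x)-\nabla\Psi(x)\cdot(x'-x).
\]
Take $f=\Psi\circ X$. The term $H_y(a)\nabla\Psi(X(y))\cdot\Delta X(y)$ vanishes for every $y$, so
\begin{equation}\label{eq:green}
\sum_{y,y'}H_y(a)c_{yy'}D_\Psi(X(y'),X(y))=\sum_{a'}\bar c_{aa'}\Psi(X(a')).
\end{equation}

\paragraph{Two Choices of $\Psi$.}
First let $\theta=1-1/\ell(\delta)$ and $\Psi(w,J)=|J|^2w^{-\theta}$. On $[\delta^2,2\delta^{-d}]$ the ratio $w^\theta/w$ lies between $1/C$ and $C$. With $q=J\dot w/w$, the second derivative of $\Psi$ in the direction $(\dot w,\dot J)$ is
\[
w^{-\theta}\bigl\{2|\dot J-\theta q|^2+\theta(1-\theta)|q|^2\bigr\}\ge\tfrac12(1-\theta)w^{-\theta}|\dot J|^2.
\]
Taylor's formula therefore gives
\[
\frac{|J'-J|^2}{w+w'}\le C\ell(\delta)\,D_\Psi((w',J'),(w,J)).
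\]
Apply \eqref{eq:green} to $X(y)=(w^a_y(z),J^a_y(z))$, which is allowed because $J_a^a=0$. Integrate over $z$ and sum over $a$. By \eqref{eq:J}, the right side of \eqref{eq:energy} is at most
\[
C\ell(\delta)\sum_{a,a'}\bar c_{aa'}d_W^2(g(a),g(a'))\le C\kappa^2\ell(\delta)\sum_{a,a'}\bar c_{aa'}(\|a-a'\|^2+\delta^2).
\]

Next apply \eqref{eq:green} to $X(y)=\sum_{a'}H_y(a')a'$ and $\Psi(x)=\|x-a\|^2$, and sum over $a$. Since harmonic functions minimize energy,
\[
\sum_{a,a'}\bar c_{aa'}\|a-a'\|^2=\sum_{y,y'}c_{yy'}\|X(y)-X(y')\|^2\le\sum_{y,y'}c_{yy'}\|y-y'\|^2.
\]
Also $\sum\bar c_{aa'}\le\sum c_{yy'}$. Hence $G_0$ satisfies \eqref{eq:avg}. Finally, set $G=g$ on $A$ and $G=G_0$ elsewhere. This moves each value by at most $C\delta$, so \eqref{eq:avg} persists. \qed

\section{Embedding at a Fixed Resolution}\label{sec:B}
\subsection{Multiscale Notation}
Let $\delta=2^{-N}$ with $N$ large. In this section $X\lesssim Y$ means $X\le\Theta(\delta)^CY$. Put
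\begin{gather*}
\lambda=8d(N+1),\qquad p=4d(N+1),\qquad\beta=2^{\lceil N^{1/3}(\log N)^{2/3}\rceil},\qquad h_k=\delta^2\beta^k,\\
L=\lceil(N/\log N)^{1/3}\rceil,\qquad\kappa=2^{3+\lceil2N/L\rceil},
\end{gather*}
and let $S$ be the least integer with $h_S\ge4\sqrt d\lambda$. These choices give $\beta^L,\kappa,N^S\lesssim1$.

We write $[a]$ for the unit mass at $a$ and $|B|$ for total mass. For finite measures on a countable set, put $\Hl(B,B')=\|\sqrt B-\sqrt{B'}\|_2^2$. This quantity is subadditive in the pair $(B,B')$ and does not increase under push-forward. Unless stated otherwise, distances in $\Omega$ are measured in $|\cdot|_\infty$.

For $0\le n\le N$ let $\gamma_n=2^{-n}$ and $V_n=\Omega\cap\gamma_n\mathbb Z^d$, and put $V=V_N$. Let $T_{n,q}$, $q\in V_n$, be the multilinear hat functions of the grid $V_n$. For $q\in V\setminus\{0\}$, let $n(q)$ be the least $n$ with $q\in V_n$. With $n=n(q)$, put $T_q=T_{n,q}$, $h_q=\gamma_n^2$ and
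\[
D_q=[q]-\sum_{x\in V_{n-1}}T_{n-1,x}(q)[x]\quad(n\ge1),\qquad D_q=[q]-[0]\quad(n=0).
\]
Telescoping the multilinear interpolants gives
\begin{equation}\label{eq:hier}
\sum_{n(q)\le n}T_q(z)D_q=\sum_{q\in V_n}T_{n,q}(z)[q]-[0].
\end{equation}

Let $\omega_{n,q}(z)=\min\{1,(4-|z-q|_\infty/\gamma_n)_+\}$. For $\mu\in\cP$ define the local masses
\[
m_{n,q}=(\mu+\delta^2\mathrm{Leb}_\Omega)(\omega_{n,q}^2)>0,\qquad m_q=m_{n(q),q}.
\]
Primes denote the same quantities for a second measure $\nu$. At each level the $\omega_{n,q}$ have bounded overlap and are $\gamma_n^{-1}$-Lipschitz. Using an optimal coupling, we obtain
\begin{equation}\label{eq:Delta}
\mathcal M:=\sum_{n,q}\gamma_n^2\Bigl(\sqrt{m_{n,q}}-\sqrt{m'_{n,q}}\Bigr)^2\le CN\,d_W^2(\mu,\nu).
\end{equation}
For a real array $c=(c_{n,q})$ put
\[
r_n[c]=\sum_{l\le n}\sum_{x\in V_l}c_{l,x}\gamma_lT_{l,x},\qquad\|c\|_\mu^2=\sum_{n,q}\gamma_n^2m_{n,q}c_{n,q}^2.
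\]
For $l\le n$ we have $\sum_{q\in V_n}m_{n,q}T_{l,x}(q)\le Cm_{l,x}$. This is trivial for $l=n$. For $l<n$ it holds because $\omega_{l,x}=1$ on the support of each $\omega_{n,q}$ involved. The Cauchy--Schwarz inequality now gives
\begin{equation}\label{eq:r}
\sum_{n,q}m_{n,q}\,r_n[c](q)^2\le CN^2\|c\|_\mu^2.
\end{equation}

Suppose now that $c$ has entries in $[0,1]$. Then $r_n[c]$ is $\lambda/8$-Lipschitz, $0\le r_N[c]-r_n[c]\le\gamma_n$, and $r_N[c]\le2$. Let $\dist_c(a,b)$ be the infimum of the integral of $r_N[c]$, with respect to Euclidean arc length, over paths in $\Omega$ from $a$ to $b$. It is concave, nondecreasing and upper semicontinuous in $c$. For $1\le k<S$ and $a,b\in V$ define
\[
\zeta_a(b)=(1-\dist_c(a,b)/h_k)_+,\qquad R_a=\|\zeta_a\|_p\in[1,2],\qquad P_a=(\zeta_a/R_a)^p.
\]
For $k=S$ put $P_a=[0]$. In all cases $P$ is a Markov kernel on $V$ that moves points by at most $h_k$ in $\dist_c$. If $k<S$ and $\dist_c(a,b)\le5h_{k-1}$, then
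\begin{equation}\label{eq:loglip}
\bigl|\sqrt{P_a(x)}-\sqrt{P_b(x)}\bigr|\le\frac{Cp}{\beta}\bigl(\sqrt{P_a(x)}+\sqrt{P_b(x)}+2^{-p/2}\bigr).
\end{equation}
Indeed, $\zeta_a/R_a$ and $\zeta_b/R_b$ differ by at most $15/\beta$ in each entry, and $y^{p/2-1}\le2y^{p/2}+2^{1-p/2}$ on $[0,1]$.

\subsection{A Stable Family of Metrics}
Given $\mu$ and measures $B^0,\dots,B^{L-1}$ on $V$, let $(c^j)$ minimize
\[
\mathcal J(c)=\sum_{j<L}\Bigl\{\sum_{k<S}\sum_aB^j(a)(R_a^{j,k})^2+\|c^j\|_\mu^2\Bigr\}
\quad\text{subject to}\quad0\le c^0\le\dots\le c^{L-1}\le1.
\]
Here $R^{j,k}$ and $P^{j,k}$ are built from $c^j$ and $h_k$. The functional is strictly convex and lower semicontinuous, so it has a unique minimizer. Write $r^j_n=r_n[c^j]$ and $\dist_j=\dist_{c^j}$. Put
\[
e^j_{n,q}=m_{n,q}\min\{\gamma_n,4r_n^j(q)/\lambda\}^2\quad(j<L,\ n<N),\qquad e^j_{n,q}=m_{n,q}\gamma_n^2\quad(j=L\text{ or }n=N).
\]
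Let $\mathcal N(n,q)$ be the set of points of $V_{\min(n+2,N)}$ within $\gamma_n$ of $q$, and let
\[
F^j=\sum_{n,q}e^j_{n,q}\sum_{a\in\mathcal N(n,q)}[a].
\]
With $B_*$ the uniform measure of mass $\delta^2$ on $V$, we require
\begin{equation}\label{eq:fix}
B^L=B_*+F^L,\qquad B^j=B_*+\varepsilon\Bigl(F^j+\sum_{k\le S}B^jP^{j,k}\Bigr)+\frac{B^{j+1}}\kappa\quad(j<L),
\end{equation}
where $\varepsilon=1/(CpSL)$ with $C$ large. Call $\alpha=(j,k,a)$, with $j<L$, $1\le k\le S$ and $a\in V$, a \emph{node of level $j$}. Put
\[
h_\alpha=h_k,\qquad u_\alpha=B^j(a)/h_k,\qquad E_\alpha=[a]-P_a^{j,k}.
\]

\begin{lem}\label{lem:metric}
For every $\mu$ the system \eqref{eq:fix} has a unique solution. For $\nu\in\cP$ and $W=d_W(\mu,\nu)$, it has the following properties.
\begin{enumerate}
\item[(a)] $|B^j|\le C$ for all $j$, and $|B^0|\le C\delta^2$.
\item[(b)] $\sum_{j<L}\bigl\{\Hl(B^j,B'^j)+\|c^j-c'^j\|_\mu^2+\sum_{k,a}B^j(a)\Hl(P_a^{j,k},P_a'^{j,k})\bigr\}\lesssim W^2$.
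\item[(c)] The potential of Lemma \ref{lem:pot} satisfies $|E_\alpha(\varphi)|\le Ch_\alpha(1+\xi_\alpha)$, where $\xi_\alpha\ge0$ and $\sum_\alpha h_\alpha u_\alpha\xi_\alpha^2\lesssim W^2+\delta^2$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Existence and (b).} Let $c,c'$ be the minimizers for arbitrary data $(\mu,B)$ and $(\nu,B')$. The Bregman divergence of $\|\cdot\|_p^2$ at $\zeta_a'$ from $\zeta_a$ is
\[
(R_a-R_a')^2+2R_aR_a'\Bigl(1-\sum_bP_a(b)^{1-1/p}P_a'(b)^{1/p}\Bigr)\ge(R_a-R_a')^2+\frac2p\Hl(P_a,P_a').
\]
Here we used $x^{1-\theta}y^\theta\le(1-2\theta)x+2\theta\sqrt{xy}$ with $\theta=1/p$. Each $\zeta_a(b)$ is convex in $c$, and the norm is monotone. Optimality of $c$ along the segment to $c'$ therefore bounds $\mathcal J(c')-\mathcal J(c)$ from below by the $B$-weighted sum of these divergences plus $\sum_j\|c^j-c'^j\|_\mu^2$. Add the inequality with the roles reversed. With the indices $j,k$ suppressed, we get
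\begin{align*}
\Xi&:=\sum(B+B')(a)\Bigl\{(R_a-R_a')^2+\frac2p\Hl(P_a,P_a')\Bigr\}+\sum\bigl(\|c-c'\|_\mu^2+\|c-c'\|_\nu^2\bigr)\\
&\le\sum(B-B')(a)(R_a'^2-R_a^2)+\sum\gamma_n^2(m_{n,q}-m'_{n,q})(c_{n,q}'^2-c_{n,q}^2).
\end{align*}
Put $H=\sum_{j<L}\Hl(B^j,B'^j)$. Since $R\le2$ and $c\le1$, the Cauchy--Schwarz inequality gives $\Xi\le C(SH+L\mathcal M)$. By \eqref{eq:r} and the properties of $\Hl$,
\[
\sum_{j\le L}\Hl(F^j,F'^j)\le C(L\mathcal M+\Xi),\qquad\sum_{j,k}\Hl(B^jP^{j,k},B'^jP'^{j,k})\le2SH+p\,\Xi.
\]
Hence the right sides of \eqref{eq:fix} differ, in the sum of $\Hl$ over $j<L$, by at most $H/4+CL\mathcal M$. For $\mu=\nu$ the map is a contraction, so it has a unique fixed point. For two fixed points we get $H\le CL\mathcal M$, and (b) follows from \eqref{eq:Delta}.

\emph{(a).} Put $X_j=\max_{i\le j}|B^i|$. Replacing $c^0,\dots,c^j$ by zero is feasible, so $\|c^j\|_\mu^2\le4SLX_j$. By \eqref{eq:r}, $|F^j|\le C(\delta^2+\|c^j\|_\mu^2)$. Thus \eqref{eq:fix} gives $X_j\le C\delta^2+X_j/4+X_{j+1}/\kappa$, and so $X_j\le C\delta^2+2X_{j+1}/\kappa$. Since $|B^L|\le C$ and $(2/\kappa)^L\le\delta^2$, (a) follows.

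\emph{(c).} Choose $C_0$ so that $g=|\nabla\varphi|/C_0$ is $1/32$-Lipschitz and at most $1$ on $\Omega$. Put $c^\varphi_{n,q}=1$ if $n=N$ or $g(q)\ge\gamma_n/4$, and $c^\varphi_{n,q}=0$ otherwise. Then $r_N[c^\varphi]\ge g$. To see this at $z$, use the level $n$ with $\gamma_n/2<g(z)\le\gamma_n$, or the level $N$ if $g(z)\le\delta$. If $c_{n,q}^\varphi=1$ and $n<N$, then $g\ge\gamma_n/8$ on the support of $\omega_{n,q}$. Summing a geometric series gives
\[
\|c^\varphi\|_\mu^2\le C(\mu(g^2)+\delta^2)\le C(W^2+\delta^2).
\]

Fix $j$ and $t\ge1$, and replace $c^i$ by $\max(c^i,c^\varphi/t)$ for all $i\ge j$. This is feasible. It increases the quadratic terms by at most $L\|c^\varphi\|_\mu^2/t^2$, and no $R_a$ increases. Put $v_k(a,b)=|\varphi(a)-\varphi(b)|/(C_0h_k)$. At level $j$ the new $\zeta_a(b)$ vanishes when $v_k(a,b)\ge t$. Hence $(R_a^{j,k})^2$ decreases by at least $(2/p)P_a^{j,k}\{v_k(a,\cdot)\ge t\}$. By optimality,
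\[
\sum_{k<S}\sum_aB^j(a)P_a^{j,k}\{v_k(a,\cdot)\ge t\}\le CpL(W^2+\delta^2)/t^2.
\]
Put $\xi_\alpha^2=\sum_bP_a^{j,k}(b)v_k(a,b)^2\mathbf 1\{v_k(a,b)\ge1\}$, which is zero for $k=S$. As $v_k\le\sqrt d/\delta^2$, summation over $O(N)$ dyadic values of $t$ proves (c).
\end{proof}

\subsection{Routing}
Fix $j<L$, and abbreviate $P^k=P^{j,k}$. Since $P^S$ is constant, every signed measure $\eta$ of mass zero on $V$ satisfies
\begin{equation}\label{eq:tel}
\eta=\sum_{k,a}(\eta P^1\cdots P^{k-1})(a)\,E_{(j,k,a)}.
\end{equation}
We need to write the coefficients as differences of positive numbers that are not too large.

For a measure $Q$ on $V\times V$, let $\partial Q$ be its first marginal minus its second. Consider a finite family $(Q_i,k(i),u_i)$ with $|Q_i|\le1$, $1\le k(i)\le S$ and $u_i>0$. Call it \emph{admissible at level $j$} if:
\begin{itemize}
\item each $Q_i$ is carried by pairs of $\dist_j$-length at most $h_{k(i)}$;
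\item for each $k$, both marginals of $\sum_{k(i)=k}u_iQ_i$ are $\lesssim B^j/h_k$ pointwise.
\end{itemize}
Put $Q_i^0=Q_i$. For $1\le k<S$, obtain $Q_i^k$ from $Q_i^{k-1}$ by a kernel on pairs, built from $P=P^k$. If $k\le k(i)$, send $(a,b)$ to $P_a\otimes P_b$. If $k>k(i)$, send it to $\sum_x\{g^+(x)[(x,a)]+g^-(x)[(a,x)]\}$, where
\[
g^\pm=\frac1{4\beta}\Bigl\{\beta\bigl(\sqrt{P_a}-\sqrt{P_b}\bigr)\pm\bigl(\sqrt{P_a}+\sqrt{P_b}\bigr)\Bigr\}^2.
\]
Since $g^+-g^-=P_a-P_b$, in both cases $\partial Q_i^k=(\partial Q_i^{k-1})P^k$. For $\alpha=(j,k,a)$, let $G^+_{\alpha i}$ and $G^-_{\alpha i}$ be the first and second marginals of $Q_i^{k-1}$ at $a$. Put $G=G^+-G^-$ and $\bar G=G^++G^-$. Thus $G_{\alpha i}=((\partial Q_i)P^1\cdots P^{k-1})(a)$.

\begin{lem}\label{lem:route}
There is $\tau=Cp^2\le\beta$ such that, for every admissible family and with $\alpha=(j,k,a)$ ranging over level $j$,
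\begin{equation}\label{eq:schur}
\sum_\alpha\tau^{-k}h_k\bar G_{\alpha i}\le2S\beta\,\tau^{-k(i)}h_{k(i)},\qquad\sum_i\bar G_{\alpha i}u_i\lesssim u_\alpha.
\end{equation}
Consequently, for all real numbers $f_i$,
\begin{equation}\label{eq:l2}
\sum_\alpha\frac{h_\alpha}{u_\alpha}\Bigl(\sum_iG_{\alpha i}f_i\Bigr)^2\lesssim\sum_i\frac{h_{k(i)}}{u_i}f_i^2.
\end{equation}
\end{lem}

\begin{proof}
By induction, the pairs in $Q_i^k$ have length at most $5h_{\max(k,k(i))}$. So \eqref{eq:loglip} applies at every step with $k>k(i)$, and gives
\[
g^\pm(x)\le(Cp^2/\beta)(P_a(x)+P_b(x)+2^{-p}).
\]
As $2^{-p}|V|\le\delta^2$, these steps have mass at most $\tau/\beta$. The other steps have mass one. Hence $|Q_i^{k-1}|\le(\tau/\beta)^{(k-1-k(i))_+}$, which proves the first inequality.

By \eqref{eq:fix}, $B^jP^k\le B^j/\varepsilon$. Also $2^{-p}|B^j|\le CB^j(x)$ for every $x$. Thus one step multiplies a bound of the form $\mathrm{const}\cdot B^j$ on both marginals by at most $N^C$, or by at most $N^C/\beta$ when $k>k(i)$. Since $N^{S}\lesssim1$,
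\begin{equation}\label{eq:marg}
\text{both marginals of }\sum_{k(i)=k'}u_iQ_i^k\text{ are }\lesssim B^j/h_{\max(k,k')}.
\end{equation}
This proves the second inequality. Finally, \eqref{eq:l2} follows from \eqref{eq:schur} by the Cauchy--Schwarz inequality, since $\tau^S\lesssim1$.
\end{proof}

We now connect consecutive levels. For $q\in V\setminus\{0\}$ and $n=n(q)$, put $u_q=32m_q$ and
\[
\vartheta_q^j=\frac\pi2\min\Bigl\{1,\Bigl(\frac{r_n^j(q)}{\lambda\gamma_n}-2\Bigr)_+\Bigr\}\quad(j<L),\qquad\vartheta_q^L=\frac\pi2,\qquad\chi_q^j=\prod_{i\le j}\cos^2\vartheta_q^i.
\]
For $j<L$ we have $\chi_q^j=1$ if $r_n^j(q)\le2\lambda\gamma_n$, and $\chi^j_q=0$ if $r_n^j(q)\ge3\lambda\gamma_n$. Also $\chi_q^L=0$. Let $k_n$ be the least $k\ge1$ with $h_k\ge4\sqrt d\lambda\gamma_n^2$, so that $\gamma_n^2\le h_{k_n}\lesssim\gamma_n^2$.

The \emph{children} of level $j$ are of two kinds.
\begin{itemize}
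\item Each node $i=(j+1,k,a)$, if $j+1<L$, with $Q_i=[a]\otimes P_a^{j+1,k}$ and $k(i)=k$. Then $\partial Q_i=E_i$.
\item Each $q\in V\setminus\{0\}$, with $Q_q=(\chi_q^j-\chi_q^{j+1})\,[q]\otimes([q]-D_q)$ and $k(q)=k_{n(q)}$. Then $\partial Q_q=(\chi_q^j-\chi_q^{j+1})D_q$.
\end{itemize}
With their weights $u_i$, the children are admissible at level $j$. For nodes, this follows from $\dist_j\le\dist_{j+1}$ and \eqref{eq:fix}. Suppose $Q_q\ne0$. Then $\chi_q^j>0$, so $r_N^j\le4\lambda\gamma_n$ within $\gamma_n$ of $q$, which gives the length bound. Also $\vartheta_q^{j+1}>0$, so $e^{j+1}_{n,q}=\gamma_n^2m_q$. The marginal bound then follows from $B^j\ge\varepsilon F^{j+1}/\kappa$. From now on, $G^\pm$ refers to this family unless stated otherwise.

For a signed measure $\sigma$ of mass zero on $\Omega$ and a node $\alpha=(j,k,a)$, put
\[
\sigma^j=\sum_q\chi_q^j\sigma(T_q)D_q,\qquad\psi_\alpha(\sigma)=(\sigma^jP^{j,1}\cdots P^{j,k-1})(a),\qquad\psi_q(\sigma)=\sigma(T_q).
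\]
By \eqref{eq:tel} at level $j+1$, or by $\sigma^L=0$, the sum of $\psi_i(\sigma)\partial Q_i$ over the children equals $\sigma^j$. Hence
\begin{equation}\label{eq:mean}
\psi_\alpha=\sum_iG_{\alpha i}\psi_i.
\end{equation}

\subsection{Definition of the Embedding}
Let $\mathcal G$ be the countable group of linear combinations of the $T_q$ with dyadic rational coefficients. It does not depend on $\mu$. For $u>0$ and $t\in2^{\mathbb Z}$, put $w_t(u)=\cos^2(\frac\pi2\log_2(u/t))$ if $u/2<t<2u$, and $w_t(u)=0$ otherwise. Then $\sum_tw_t(u)=1$, and
\[
\sum_tt\bigl(\sqrt{w_t(u)}-\sqrt{w_t(u')}\bigr)^2\le C(\sqrt u-\sqrt{u'})^2.
\]
For a finite measure $\Gamma$ on $\mathcal G$, let $\check\Gamma$ be its image under $f\mapsto-f$. Let $\mathrm{CP}(\Gamma)$ be the law of the sum of the points of a Poisson process with intensity $\Gamma$. Define measures on $\mathcal G$, by downward induction on the level, by
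\[
\Lambda_q=\sum_tw_t(u_q)\,t\,[T_q/t],\qquad
\Gamma_\alpha=\sum_i(G^+_{\alpha i}\Lambda_i+G^-_{\alpha i}\check\Lambda_i),\qquad
\Lambda_\alpha=\sum_tw_t(u_\alpha)\,t\,\mathrm{CP}(\Gamma_\alpha/t).
\]
All these measures have finite moments. For every index $i$, whether a node or a vertex $q$, induction and \eqref{eq:mean} give
\begin{equation}\label{eq:Lam}
u_i/2\le|\Lambda_i|\le2u_i,\qquad\int\sigma(f)\,d\Lambda_i(f)=\psi_i(\sigma).
\end{equation}
With every object computed from $\mu$, and $\mathbf i=\sqrt{-1}$, we set
\[
\Phi_N\mu=\Bigl(\sqrt{h_i\Lambda_i(f)}\;e^{\mathbf i\mu(f)}\Bigr)_{i,\,f\in\mathcal G}.
\]

\subsection{The Lipschitz Bound}
Let $\mu_s$ be a geodesic from $\mu$ to $\nu$, and let $W=d_W(\mu,\nu)$. By \eqref{eq:Delta} and Lemma \ref{lem:metric}(b), the finitely many quantities $\sqrt{u_i}$, $c^j$ and $\sqrt{P_a(b)}$ are Lipschitz in $s$. So are the square roots of the entries of the $Q_i$ and of the pair kernels, and hence so are the $\sqrt{G^\pm_{\alpha i}}$.

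For times $s<s'$, use primes for time $s'$, and put $\sigma=\mu_{s'}-\mu_s$ and
\[
\mathcal D_i=\Hl(\Lambda_i,\Lambda_i')+\int\sigma(f)^2\,d\Lambda_i(f).
\]
Then $\|\Phi_N\mu_s-\Phi_N\mu_{s'}\|^2\le2\sum_ih_i\mathcal D_i$. Two Poisson processes have Hellinger affinity $e^{-\Hl(\Gamma,\Gamma')/2}$. Therefore
\[
\Hl(\mathrm{CP}(\Gamma),\mathrm{CP}(\Gamma'))\le\Hl(\Gamma,\Gamma'),\qquad
\int\sigma(f)^2d\,\mathrm{CP}(\Gamma)=\int\sigma(f)^2d\Gamma+\Bigl(\int\sigma(f)\,d\Gamma\Bigr)^2.
\]
Combining these facts with \eqref{eq:mean}, \eqref{eq:Lam} and the subadditivity of $\Hl$, we obtain
\begin{align}
\mathcal D_q&\le C\Bigl\{\frac{\psi_q(\sigma)^2}{u_q}+\bigl(\sqrt{u_q}-\sqrt{u_q'}\bigr)^2\Bigr\},\notag\\
\mathcal D_\alpha&\le C\Bigl\{\sum_i\bar G_{\alpha i}\mathcal D_i+\frac{\psi_\alpha(\sigma)^2}{u_\alpha}+\bigl(\sqrt{u_\alpha}-\sqrt{u_\alpha'}\bigr)^2+\sum_{i,\pm}u_i'\Bigl(\sqrt{G^\pm_{\alpha i}}-\sqrt{G'^\pm_{\alpha i}}\Bigr)^2\Bigr\}.\label{eq:rec}
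\end{align}
In particular, $s\mapsto\Phi_N\mu_s$ is Lipschitz. It remains to bound its speed at a time $s$ at which all the quantities above are differentiable. Put $\mathcal S_i=\limsup_{s'\downarrow s}\mathcal D_i/(s'-s)^2$, and let $\dot\mu(T_q)=\E\,\partial_s^+T_q(z_s)$. We estimate the last three terms of \eqref{eq:rec} in turn.

\paragraph{The Weights.}
By \eqref{eq:Delta} and Lemma \ref{lem:metric}(b), $\sum_ih_i(\partial_s\sqrt{u_i})^2\lesssim W^2$.

\paragraph{The Means.}
For $q\in V_n$, put $\mathcal E_{n,q}=\E[|z_1-z_0|^2\,\mathbf 1\{|z_s-q|_\infty\le\gamma_n\}]$. Then $\sum_{n,q}\mathcal E_{n,q}\le CNW^2$. The Cauchy--Schwarz inequality gives $h_q\psi_q(\dot\mu)^2/u_q\le C\mathcal E_{n(q),q}$, and hence $\sum_qh_q\mathcal S_q\lesssim W^2$.

Now fix $j<L$. For $z\in\Omega$, let $\bar n(z)$ be the largest $n\le N$ with $r_N^j(z)\le\lambda\gamma_n$. Suppose $z$ lies in the support of $T_q$. The Lipschitz bound on $r^j$ shows that $\chi_q^j=1$ if $n(q)\le\bar n(z)$, and that $\chi_q^j=0$ if $n(q)\ge\bar n(z)+3$. Put $n=\bar n(z_s)$. By \eqref{eq:hier}, the signed measure
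\[
\sum_q\chi_q^j\,\partial_s^+T_q(z_s)\,D_q
\]
is carried by the points of $V_{\min(n+2,N)}$ in one closed cell of $V_n$ that contains $z_s$. It has mass zero and total variation at most $C|z_1-z_0|/\gamma_n$. Write it as a combination of the measures $[a]-[q]$, where $q$ is a fixed corner of that cell, and take expectations. We obtain
\[
\dot\mu^j=\sum_{\iota=(n,q,a)}f_\iota([a]-[q]),\qquad f_\iota^2\le Cm_{n,q}\gamma_n^{-2}\mathcal E_{n,q}.
\]
Here $a\in\mathcal N(n,q)$, and only those $(n,q)$ occur for which $\bar n(z)=n$ at some $z$ within $\gamma_n$ of $q$.

For such $(n,q)$ we have $r_N^j\le2\lambda\gamma_n$ within $\gamma_n$ of $q$. Moreover, either $n=N$ or $r_n^j(q)\ge\lambda\gamma_n/4$, so $e^j_{n,q}=\gamma_n^2m_{n,q}$. Since $B^j\ge\varepsilon F^j$, the family $Q_\iota=[(a,q)]$, $k(\iota)=k_n$, $u_\iota=m_{n,q}$ is admissible. Applying \eqref{eq:l2} to it gives
\[
\sum_\alpha h_\alpha\psi_\alpha(\dot\mu)^2/u_\alpha\lesssim W^2.
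\]

\paragraph{The Coefficients.}
We claim that $\sum_{\alpha,i,\pm}h_\alpha u_i\bigl(\partial_s\sqrt{G^\pm_{\alpha i}}\bigr)^2\lesssim W^2$. Fix $j$, $k$, and $k'=k(i)$. The measures $G^\pm_{(j,k,\cdot),i}$ are push-forwards of a measure on sequences of pairs, in which the terms $g^+$ and $g^-$ are kept separate. The weight of a sequence is a product of $k$ factors: one from $Q_i$, and one from each of the $k-1$ kernels. It suffices to bound the derivative of the square root of this product, one factor at a time. A nonnegative differentiable function has zero derivative at its zeros, so only sequences of positive weight contribute.

Suppose that factor $l\ge0$ is differentiated. As in Lemma \ref{lem:route}, the later kernels have total mass at most $(\tau/\beta)^{(k-1-\max(l,k'))_+}$. The product of this mass and $h_k$ is $\lesssim h_{\max(l,k')}$.

If $l\ge1$, the squared derivatives of the square roots of the entries of the $l$th kernel at $(a,b)$ sum to at most
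\[
C\beta\Bigl(\bigl\|\partial_s\sqrt{P_a^{j,l}}\bigr\|_2^2+\bigl\|\partial_s\sqrt{P_b^{j,l}}\bigr\|_2^2\Bigr).
\]
By \eqref{eq:marg}, the contribution is $\lesssim\sum_aB^j(a)\|\partial_s\sqrt{P_a^{j,l}}\|_2^2$, which is $\lesssim W^2$ by Lemma \ref{lem:metric}(b).

If $l=0$, the contribution is $\lesssim\sum_ih_iu_i\|\partial_s\sqrt{Q_i}\|_2^2$. For nodes this is again bounded by Lemma \ref{lem:metric}(b). For vertices, $(\chi_q^j-\chi_q^{j+1})^{1/2}$ is a product of sines and cosines of the angles $\vartheta_q^{j'}$. Their contribution is therefore
\[
\lesssim\sum_{j'<L}\sum_qm_q\,r_{n(q)}[\partial_sc^{j'}](q)^2\lesssim W^2,
\]
by \eqref{eq:r} and Lemma \ref{lem:metric}(b). This proves the claim.

\paragraph{Conclusion.}
Put $\mathcal S^j=\sum_{k,a}\tau^{-k}h_k\mathcal S_{(j,k,a)}$ and $\mathcal S^L=0$. The three estimates, \eqref{eq:rec} and the first inequality of \eqref{eq:schur} give
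\[
\mathcal S^j\le CS\beta\,\mathcal S^{j+1}+\Theta(\delta)^CW^2.
\]
Only the factor $CS\beta$ is iterated, and $(CS\beta)^L\lesssim1$. Hence $\sum_ih_i\mathcal S_i\lesssim W^2$ for almost every $s$. Integration yields $\|\Phi_N\mu-\Phi_N\nu\|\lesssim W$.

\subsection{The Inverse Bound}
Put $\sigma=\nu-\mu$, $W=d_W(\mu,\nu)$ and $\rho=\|\Phi_N\mu-\Phi_N\nu\|$. All unprimed objects are computed from $\mu$. Define
\[
X_i=\int\sin\sigma(f)\,d\Lambda_i(f),\qquad Y_i=\int(1-\cos\sigma(f))\,d\Lambda_i(f).
\]
For $x,x'\ge0$ we have $|x-xe^{\mathbf i\theta}|\le2|x-x'e^{\mathbf i\theta}|$. Together with $X_i^2\le2|\Lambda_i|Y_i$, this gives
\begin{equation}\label{eq:XY}
\sum_ih_iY_i\le2\rho^2,\qquad\sum_ih_iX_i^2/u_i\le8\rho^2.
\end{equation}

\paragraph{Vertices.}
We claim that
\begin{equation}\label{eq:leaf}
\sum_qh_q|\sigma(T_q)-X_q|\le C\rho^2.
\end{equation}
If $|\sigma(T_q)|\le u_q/2$, then $|\sigma(T_q)-X_q|\le Y_q$, because $|x-\sin x|\le1-\cos x$ on $[-1,1]$. Otherwise $m_q'\ge\sigma(T_q)>16m_q$. By \eqref{eq:Lam}, the block of $\Phi_N$ indexed by $q$ then has squared norm at least $16h_qm_q'$ at $\nu$, and at most $4h_qm_q'$ at $\mu$. So this block contributes at least $4h_q\sigma(T_q)$ to $\rho^2$, while $|\sigma(T_q)-X_q|\le2\sigma(T_q)$. This proves \eqref{eq:leaf}.

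\paragraph{Nodes.}
Put $\tilde X_\alpha=\sum_iG_{\alpha i}X_i$ and $\tilde Y_\alpha=\sum_i\bar G_{\alpha i}Y_i$. The characteristic function of a compound Poisson law gives
\[
X_\alpha=\sum_tw_t(u_\alpha)\,t\,e^{-\tilde Y_\alpha/t}\sin(\tilde X_\alpha/t).
\]
Since $|x-e^{-y}\sin x|\le x^2+|x|\sqrt y\le2x^2+y$ for $y\ge0$, we have
\[
|\tilde X_\alpha-X_\alpha|\le4\tilde X_\alpha^2/u_\alpha+\tilde Y_\alpha.
\]
Lemma \ref{lem:route} and \eqref{eq:XY} now yield
\begin{equation}\label{eq:node}
\sum_\alpha h_\alpha|\tilde X_\alpha-X_\alpha|\lesssim\rho^2,\qquad\sum_\alpha h_\alpha(\tilde X_\alpha-X_\alpha)^2/u_\alpha\lesssim\rho^2.
\end{equation}

\paragraph{Conclusion.}
By \eqref{eq:tel}, the sum of $\tilde X_\alpha E_\alpha$ over level $j$ equals the sum of $X_i\partial Q_i$ over the children of that level. Summing over $j$ gives
\[
\sum_q\sigma(T_q)D_q=\sum_q(\sigma(T_q)-X_q)D_q+\sum_q(1-\chi_q^0)X_qD_q+\sum_{\alpha\text{ of level }0}X_\alpha E_\alpha+\sum_\alpha(\tilde X_\alpha-X_\alpha)E_\alpha.
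\]
Apply both sides to the potential $\varphi$ of Lemma \ref{lem:pot}. It satisfies $|D_q(\varphi)|\le Ch_q$, and it differs from its multilinear interpolant on $V$ by at most $C\delta^2$. By \eqref{eq:hier}, the left side is at least $W^2/2-C\delta^2$. The four terms on the right are bounded as follows.
\begin{itemize}
\item The first is at most $C\rho^2$, by \eqref{eq:leaf}.
\item If $\chi_q^0<1$, then $e^0_{n(q),q}=h_qm_q$. So the sum of $h_qu_q$ over these $q$ is $\lesssim|B^0|\lesssim\delta^2$. By \eqref{eq:XY}, the second term is $\lesssim\rho\delta$.
\item The third is $\lesssim\rho(W+\delta)$, by \eqref{eq:XY} and Lemma \ref{lem:metric}(a),(c).
\item The fourth is $\lesssim\rho^2+\rho(W+\delta)$, by \eqref{eq:node} and Lemma \ref{lem:metric}(c).
\end{itemize}
Thus $W^2\lesssim\rho^2+\rho(W+\delta)+\delta^2$, and so $W\lesssim\rho+\delta$. This completes the proof of Proposition \ref{prp:emb}. \qed

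\section{Proofs of the Main Results}\label{sec:C}
\subsection{Proof of Theorem \ref{thm:main}}
Fix $\mu_*\in\cP$. With the constant of Proposition \ref{prp:emb} and $N_0\ge2$, define
\[
\Log\mu=\bigoplus_{N\ge N_0}\frac{\Phi_N\mu-\Phi_N\mu_*}{N\,\Theta(2^{-N})^C}.
\]
This map is $1$-Lipschitz. For every $\delta=2^{-N}$ with $N\ge N_0$,
\begin{equation}\label{eq:inv}
d_W(\mu,\nu)\le\Theta(\delta)^C(\|\Log\mu-\Log\nu\|+\delta).
\end{equation}
In particular, it is injective. Define $\Exp$ on $A=\Log(\cP)$ as its inverse.

Put $\delta_i=2^{-2^i}$ for $i\ge i_0$, where $2^{i_0}\ge N_0$. Let $Y_{i_0-1}=A$. Obtain $Y_i$ from $Y_{i-1}$ by adding a maximal set of points, each at distance at least $\delta_i$ from all other points of $Y_i$. Every point of $\mathcal H$ is then within $\delta_i$ of $Y_i$. Two distinct points of $Y_i$ that are not both in $A$ are at least $\delta_i$ apart.

We extend $\Exp$ to $Y_i$ inductively, so that on $Y_i$
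\begin{equation}\label{eq:ind}
d_W(\Exp y,\Exp y')\le\kappa_i(\|y-y'\|+\delta_i).
\end{equation}
Put $\kappa_{i_0-1}=1$. On $Y_{i-1}$, the hypothesis of Proposition \ref{prp:ext} holds with $\delta=\delta_i$ and $\kappa=\max\{2\kappa_{i-1},\Theta(\delta_i)^C\}$. For pairs in $A$ this is \eqref{eq:inv}. For the other pairs it follows from the previous step and separation. The proposition gives \eqref{eq:ind} with
\[
\kappa_i=C2^{i/2}\max\{2\kappa_{i-1},\Theta(\delta_i)^C\}.
\]
Hence $\kappa_i\le C^i2^{i^2}\Theta(\delta_i)^C$. Since $\log\Theta(\delta_i)$ grows exponentially in $i$, we have $\kappa_i\le\Theta(\delta_i)^{C}$ after enlarging $C$.

Let $y\in\bigcup_kY_k$, and choose $y_k\in Y_k$ within $\delta_k$ of $y$, with $y_k=y$ for large $k$. Then
\[
d_W(\Exp y_i,\Exp y)\le\sum_{k\ge i}3\kappa_{k+1}\delta_k\le\Theta(\delta_i)^C\delta_i,
\]
because the terms with $k>i$ are at most $C\delta_k^{1/2}=C\delta_{k-1}$. Now let $y,y'\in\bigcup_kY_k$ be at distance $t\in[\delta_i,\delta_{i-1})$, with $i>i_0$. The last bound and \eqref{eq:ind} give
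\[
d_W(\Exp y,\Exp y')\le t\,\Theta(\delta_i)^C\le t\,\Theta(t)^{C},
\]
where we used $\delta_i>t^2$. For $t\ge\delta_{i_0}$ the same bound holds because $\cP$ is bounded. The set $\bigcup_kY_k$ is dense and $\cP$ is complete, so $\Exp$ extends to $\mathcal H$ with this modulus. \qed

\subsection{Proofs of Corollaries \ref{cor:geo} and \ref{cor:stat}}
\begin{proof}[Proof of Corollary \ref{cor:geo}]
For (i), compose the map with $\Log$, extend it by Kirszbraun's theorem for Hilbert spaces, and compose with $\Exp$.

For (ii), apply the Johnson--Lindenstrauss lemma to the images under $\Log$ of the $n$ centers. This gives a $1$-Lipschitz map of these points into $\mathbb R^k$ with a $2$-Lipschitz inverse. Extend the two maps by Kirszbraun's theorem to $a:\mathcal H\to\mathbb R^k$ and $b:\mathbb R^k\to\mathcal H$. For $\mu\in\mathcal K$ we have $\|b(a(\Log\mu))-\Log\mu\|\le3\delta$. Take $a\circ\Log$ as the encoder and $\Exp\circ\,b$ as the decoder.
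\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stat}]
The Hilbert space sample mean has mean squared error at most $d/n$. Theorem \ref{thm:main} and Jensen's inequality give the first bound.

Write an affine subspace as $U=m+\operatorname{ran}\Pi$, where $\Pi$ is an orthogonal projection of rank at most $M$, $\Pi m=0$ and $\|m\|\le\sqrt d$. Then
\[
\dist(g,U)^2-\|g\|^2=-\langle g\otimes g,\Pi\rangle-2\langle g,m\rangle+\|m\|^2.
\]
This is a linear functional, of norm at most $C\sqrt{M+1}$, of the bounded vector $(g\otimes g,g,1)$. The class of such functions has Rademacher complexity at most $C\sqrt{(M+1)/n}$. By the identity $2\min(x,y)=x+y-|x-y|$ and the contraction principle, taking minima of $K$ of them multiplies this bound by at most $K$. Symmetrization gives
\[
\E\min_c\dist(\Log\nu,\hat U_c)^2\le R_{K,M}+CK\sqrt{(M+1)/n}.
\]
Since $\nu=\Exp(\Log\nu)$, Theorem \ref{thm:main} and Jensen's inequality give the second bound. For the last assertion, take $U_c=\{\Log\mu_c\}$ and use that $\Log$ is $1$-Lipschitz.
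\end{proof}

\end{document}
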